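\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Esc}{\operatorname{Esc}}

\title{\bf Cutting down and regluing uniform spanning trees\\ in three and in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Delete each edge of a uniform spanning tree with probability $p$, and glue the fragments back into a spanning tree uniformly at random. We prove an inequality, valid on every finite graph, which bounds what the fragments remember about the branches of the tree. In a cube of side $2n$ in $\Z^3$, we deduce that the geometries of the old and the new tree are asymptotically independent if and only if $pn^\beta\to\infty$, where $\beta$ is the growth exponent of loop-erased random walk. On high-dimensional transitive graphs with $N$ vertices, the two trees converge to independent Brownian continuum random trees if and only if $p\sqrt N\to\infty$. The same thresholds govern the edge-swap Markov chain.
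\end{abstract}

\section{Introduction}

Random cutting of trees goes back to Meir and Moon \cite{MM}, who counted the cuts needed to isolate the root. Attention later moved from the number of cuts to the pieces they leave. Aldous and Pitman \cite{AP} cut the Brownian continuum random tree (CRT) along its skeleton and obtained the additive coalescent by reversing time. Addario-Berry, Broutin and Holmgren \cite{ABH} and Bertoin and Miermont \cite{BMi} found that the cutting process can be reassembled into a new CRT. Broutin and Wang \cite{BW} extended these identities to the $\boldsymbol p$-trees of Camarri and Pitman \cite{CP} and to their scaling limits, and described random regluings which undo the cuts. Their point of view is that one learns about a random tree by destroying part of it and recombining the pieces.

All these results concern mean-field trees. A $\boldsymbol p$-tree is a random spanning tree of a complete graph with product weights, and contracting fragments produces another graph of the same kind \cite{Pi}. This is why the regluing can be computed. On a lattice, the contracted graph is an irregular random network and no such formula is available. The basic question still makes sense: \emph{how finely must a spanning tree be cut before its fragments no longer remember its shape?}

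Since regluing amounts to resampling, this is a question of noise sensitivity in the sense of Benjamini, Kalai and Schramm \cite{BKS}. For planar critical percolation, Schramm and Steif \cite{SS} obtained polynomial bounds from algorithms that read each bit with small probability, and Garban, Pete and Schramm \cite{GPS} found the exact threshold. Israeli and Peled \cite{IP} found the threshold for the minimum spanning tree of the complete graph. These works rely on an underlying product measure, which the edges of a uniform spanning tree (UST) do not have. The closest earlier work on the UST is that of Benoist, Dumaz and Werner \cite{BDW}, who construct the scaling limit of the cutting and regluing process in the plane.

We find the exact threshold in two settings. The first is dimension three. There the UST has non-trivial scaling limits \cite{Ko,ACHS}, but they have no explicit description, and the value of the growth exponent $\beta$ is unknown. The second is the class of high-dimensional graphs, on which the UST converges to the CRT \cite{PR,ANS}. In both cases the tree forgets its shape as soon as the number of cuts on a typical branch tends to infinity, however slowly. To our knowledge, neither threshold was known.

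Both results come from one inequality. We reveal the edges of the tree in random order, and at each moment we sample the remainder by Wilson's algorithm on the contracted graph. If the walks of the algorithm rarely visit any given fragment, revealing the next edge gives little information. This is the principle of \cite{SS}. What makes it usable here is that the mean Green function of the contracted graph is known exactly. It only remains to bound the edge boundaries of the fragments.

\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec:prelim} collects notation and the published results we use, and Section~\ref{sec:results} states the theorems. The general inequality is proved in Section~\ref{sec:general}. We apply it to dimension three in Section~\ref{sec:three}, to high dimensions in Section~\ref{sec:high}, and to the edge-swap chain in Section~\ref{sec:swap}. The geometric estimate needed in dimension three is proved in Section~\ref{sec:boundary}.

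\section{Notation, models and preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Wilson's algorithm and uniform spanning trees}

Let $G$ be a finite connected multigraph with a root vertex $\partial$, and let $T$ be its UST, seen as a set of edges. We write $d_T$ for the graph distance in $T$. The \emph{branch} $\gamma_x$ is the path in $T$ from $x$ to $\partial$, and $|\gamma_x|$ is its number of edges. The following facts can be found in \cite[Chapters 2, 4 and 10]{LP}.

\begin{itemize}
\item Conditioning on the presence or absence of some edges amounts to contracting or deleting them.
\item The branches from $x_1,\dots,x_k$ can be obtained by successive loop-erasures from $k$ independent random walks started at these points and stopped at $\partial$ (Wilson's algorithm). The same map, applied to weighted walks, gives the branches of the weighted spanning tree.
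\item There is an orthogonal projection matrix $Y$ such that $\Pb(e\in T)=Y(e,e)$ and $\Cov(\one_{e\in T},\one_{e'\in T})=-Y(e,e')^2$ for $e\ne e'$. Moreover $Y(e,e)$ is the effective resistance between the ends of $e$.
\item $T$ is negatively associated. Identifying vertices of $G$ makes $T$ stochastically smaller.
\end{itemize}
The \emph{wired} UST of a finite set $\Omega\subset\Z^3$ is the UST of the graph in which $\Z^3\setminus\Omega$ is identified to a single vertex $\partial$.

\subsection{Cutting and regluing}

Let $S_p$ be obtained by deleting each edge of $T$ independently with probability $p$. Its connected components, isolated vertices included, are the \emph{fragments}. Independent thinning preserves negative association, so $S_p$ is negatively associated.

All spanning trees have the same number of edges. Hence, given $S_p$, the tree $T$ is uniform among the spanning trees containing $S_p$. The \emph{reglued tree} $T^p$ is a second, conditionally independent, sample from this law. For a function $f$ of the tree, put
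\[
V_p(f):=\Var\big(\E[f(T)\mid S_p]\big)=\Cov\big(f(T),f(T^p)\big).
\]
This is non-increasing in $p$, and $|\Cov(f(T),h(T^p))|\le V_p(f)^{1/2}$ whenever $|h|\le1$.

In the \emph{edge-swap chain} $(T(t))_{t\ge0}$, each edge of the current tree is removed at rate one and replaced by a uniform edge among those of $G$ which reconnect the two pieces. The chain is reversible for the uniform law, and we start it from $T(0)=T$.

\subsection{The uniform spanning tree in three dimensions}

Let $B(x,r)$ be the set of points of $\Z^3$ within Euclidean distance $r$ of $x$, and let $\cU$ be the UST of $\Z^3$. Let $\beta\in(1,5/3]$ be the growth exponent of loop-erased random walk \cite{La,Sh}, and set
\[
\alpha:=2-\beta\in(0,1).
\]
We use two published inputs. First, let $\gamma$ be the loop-erasure of an infinite simple random walk from $0$, and let $X$ be an independent walk from $0$. Stop both when they leave $B(0,r)$. Then, for $r\ge1$,
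\begin{equation}\label{eq:es}
\Pb(X\text{ does not visit }\gamma\text{ after time }0)\le Cr^{-\alpha}.
\end{equation}
See \cite[Corollary 1.3]{LS}, and \cite[Section 6]{Sh} for the equivalence of the usual variants of this probability.

Second, Angel, Croydon, Hernandez-Torres and Shiraishi \cite{ACHS} prove that the rescaled tree $\cU$ is tight as a measured real tree continuously embedded in $\mathbb R^3$, and they compare its intrinsic balls with Euclidean ones. We need the following consequences. With probability tending to one as $\lambda\to\infty$, uniformly in $r\ge1$:
\begin{itemize}
\item[(U1)] any two points of $B(0,r)$ are joined in $\cU$ by a path of length at most $\lambda r^\beta$ which stays in $B(0,\lambda r)$;
\item[(U2)] if the two points are at Euclidean distance at least $r/10$, this path has length at least $r^\beta/\lambda$.
\end{itemize}
In addition:
\begin{itemize}
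\item[(U3)] for each $\epsilon>0$, the least number of $d_{\cU}$-balls of radius $\epsilon r^\beta$ needed to cover $B(0,r)$ is tight over $r\ge1$.
\end{itemize}

\subsection{High-dimensional graphs and the continuum random tree}

Let $G_N$ be a sequence of connected vertex-transitive graphs with $N\to\infty$ vertices. Let $X$ be the lazy random walk and $t_{\rm mix}$ its mixing time. The hypothesis of \cite{ANS} is that, for some $a>0$,
\begin{equation}\tag{H}\label{H}
t_{\rm mix}=O(N^{1/2-a})\qquad\text{and}\qquad\sum_{t\le\sqrt N}(t+1)\Pb_x(X_t=x)=O(1).
\end{equation}
It holds for tori of fixed dimension $d\ge5$, hypercubes, transitive expanders and complete graphs. Under \eqref{H} there are numbers $\ell_N$, with $c\sqrt N\le\ell_N\le C\sqrt N$, such that
\begin{equation}\label{eq:crt}
\ell_N^{-1}T\longrightarrow\mathcal T
\end{equation}
in distribution for the Gromov--Hausdorff--Prokhorov (GHP) topology \cite[Theorem 1.5]{ANS}. Here $T$ carries its graph distance and the uniform measure, and $\mathcal T$ is the CRT.

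The subtree of $\mathcal T$ spanned by $j+1$ random points is given by line-breaking \cite{Al}. One cuts $\mathbb R_+$ at the points of a Poisson process of intensity $t\,dt$, and attaches each of the first $j$ segments at a uniform point of the previous ones.

For a set of vertices $W$ with hitting time $\tau_W$, put
\begin{equation}\label{eq:theta}
\theta_W:=\max_x\sum_{t\ge0}(t+1)\Pb_x(X_t=x,\ t<\tau_W).
\end{equation}
Let $W$ be the path in $T$ between two independent uniform vertices. Michaeli, Nachmias and Shalev \cite{MNS} bound the capacity of this path from below, and deduce that under \eqref{H}
\begin{equation}\label{eq:mns}
\text{the random variables $\theta_W$ are tight.}
\end{equation}

\section{Main results}\label{sec:results}

\subsection{What the fragments remember}

Let $\rho$ be a probability measure on the vertices of $G$. A \emph{$k$-branch observable} is a function of the form
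\[
f(T)=\sum_{x_1,\dots,x_k}\rho(x_1)\cdots\rho(x_k)\,F(\gamma_{x_1},\dots,\gamma_{x_k}),\qquad |F|\le1.
\]
No regularity is required of $F$. Let $R(\rho)$ be the energy of the unit current flow from $\rho$ to $\partial$ in $G$. Let $D_p$ be the largest number of edges of $G$ leaving a fragment of $S_p$ other than the fragment of $\partial$, with $D_p=0$ if there is no such fragment.

\begin{thm}\label{thm:general}
On every finite connected rooted multigraph, every $k$-branch observable satisfies
\[
V_p(f)\le11k\int_p^1\big(s\,R(\rho)\,\E D_s\big)^{1/3}\,\frac{ds}s,\qquad 0<p\le1.
\]
\end{thm}

\subsection{The threshold in three dimensions}

Let $T$ be the wired UST of $\Lambda_n=\Z^3\cap(-n,n)^3$. Fix distinct points $z_1,\dots,z_k\in(-1,1)^3$. Let $x_i$ be a lattice point nearest to $nz_i$, and let $x_0=\partial$. We record the shapes of the branches and the intrinsic distances by
\[
\Gamma_n(T):=\Big(\big(n^{-1}\gamma_{x_i}\big)_{1\le i\le k},\ \big(n^{-\beta}d_T(x_i,x_j)\big)_{0\le i,j\le k}\Big),
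\]
where the branches are compared in the Hausdorff distance. These variables are tight. We call two tight sequences \emph{asymptotically independent} if every subsequential limit of their joint law is a product measure.

\begin{thm}\label{thm:three}
\begin{itemize}
\item[a)] If $\rho$ is uniform on $\Lambda_n$, then every $k$-branch observable satisfies
\[
V_p(f)\le Ck\,(pn^\beta)^{-1/(4\beta)},
\]
where $C$ is universal.
\item[b)] Let $p=p_n$. Then $\Gamma_n(T)$ and $\Gamma_n(T^p)$ are asymptotically independent if and only if $p_nn^\beta\to\infty$.
\item[c)] If $p_nn^\beta\to0$, then $\Gamma_n(T)=\Gamma_n(T^p)$ with probability tending to one.
\end{itemize}
\end{thm}

\subsection{The threshold in high dimensions}

\begin{thm}\label{thm:high}
Suppose that \eqref{H} holds, and let $p=p_N$. The pair $(\ell_N^{-1}T,\ell_N^{-1}T^p)$ converges in distribution, for the GHP topology, to two independent Brownian CRTs if and only if $p_N\sqrt N\to\infty$. If $p_N\sqrt N\to0$, it converges to $(\mathcal T,\mathcal T)$.
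\end{thm}

\subsection{Cutting and regluing one edge at a time}

\begin{cor}\label{cor:swap}
In the setting of Theorem~\ref{thm:three}, the variables $\Gamma_n(T(0))$ and $\Gamma_n(T(t_n))$ are asymptotically independent if $t_nn^\beta\to\infty$, and equal with probability tending to one if $t_nn^\beta\to0$.

Under \eqref{H}, the pair $(\ell_N^{-1}T(0),\ell_N^{-1}T(t_N))$ converges to two independent CRTs if $t_N\sqrt N\to\infty$, and to $(\mathcal T,\mathcal T)$ if $t_N\sqrt N\to0$.
\end{cor}

\noindent\textbf{Remarks.}
\textbf{i.} The chain therefore needs of order $n^{3-\beta}$ swaps to renew the geometry of the tree in dimension three, and of order $\sqrt N$ in high dimensions. By then only a vanishing fraction of the edges has moved.

\textbf{ii.} In the reverse transformations of \cite{BW}, one knows the genealogy of the cuts. Theorems~\ref{thm:three} and~\ref{thm:high} show that, without it, small fragments carry no information on the macroscopic tree, even when their positions in the graph are known.

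\textbf{iii.} The thresholds are exact, but we do not claim that the exponents $1/3$ and $1/(4\beta)$ are optimal. Dimensions two and four are not treated here.

\section{Cutting down the spanning tree of an arbitrary graph}\label{sec:general}

Fix a $k$-branch observable $f$. For a forest $S$, let $G/S$ be the graph obtained by contracting $S$ and discarding loops. Sums over $e$ below run over the edges of $G/S$. Write $\E_S$ and $\Cov_S$ for expectation and covariance under the uniform law on spanning trees containing $S$. Put
\[
r_S(e):=\E_S[\one_{e\in T}],\qquad a_S(e):=\Cov_S(f,\one_{e\in T}),\qquad I(S):=\sum_e\frac{a_S(e)^2}{r_S(e)}.
\]
Let $g_S\ge0$ be the potential of the unit current flow from $\rho$ to $\partial$ in $G/S$, with $g_S(\partial)=0$. We view it as a function on the vertices of $G$. The energy of this flow is
\[
R_S:=\sum_x\rho(x)g_S(x)=\sum_{e=\{u,v\}}\big(g_S(u)-g_S(v)\big)^2.
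\]

\subsection{Revealing the edges in random order}

The contraction process in the next proof is the one studied in \cite{BDW}. Following a variance along successive conditionings is a standard device; see \cite{CE}. Martingales for resistances under such conditionings were used in \cite{Mo,Sc}.

\begin{lem}\label{lem:reveal}
For $0<p\le1$,
\[
V_p(f)=\int_p^1\E I(S_s)\,\frac{ds}s\qquad\text{and}\qquad\E R_{S_p}=p\,R(\rho).
\]
\end{lem}

\begin{proof}
Give the edges of $T$ independent exponential clocks of rate one, and let $S(t)$ be the set of those which have rung by time $t$. Then $(T,S(t))$ is distributed as $(T,S_{e^{-t}})$. Given the history up to time $t$, the tree $T$ is uniform among the spanning trees containing $S(t)$. So $S(\cdot)$ is a finite Markov chain which jumps from $S$ to $S+e$ at rate $r_S(e)$.

The martingale $\E_{S(t)}f$ starts from a constant, and it jumps by $a_S(e)/r_S(e)$ when $e$ is added. Its variance therefore has derivative $\E I(S(t))$. This gives the first identity.

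Contracting $e=\{u,v\}$ changes the Green function by a matrix of rank one, and
\[
R_S-R_{S+e}=\frac{(g_S(u)-g_S(v))^2}{r_S(e)}.
\]
Multiplying by the rates and summing over $e$, we obtain $\frac d{dt}\E R_{S(t)}=-\E R_{S(t)}$.
\end{proof}

\subsection{The information in one more edge}

\begin{prop}\label{prop:influence}
Let $S$ be a forest, and suppose that at most $D$ edges leave each component of $S$ which does not contain $\partial$. Then $I(S)\le11k\,(R_SD)^{1/3}$.
\end{prop}

We fix $S$, work on $G/S$, and drop the subscript $S$ from $r$, $a$, $g$ and the expectations. The proof combines two bounds. The first uses the tree and the second uses the walks.

\begin{lem}\label{lem:two}
Let $A$ be a set of edges of $G/S$, and let $I_A:=\sum_{e\in A}a(e)^2/r(e)$. Then
\begin{align}
I_A&\le\Var\big(\E[f\mid T\cap A]\big),\label{eq:bessel}\\
I_A&\le k\max_{e=\{u,v\}\in A}\frac{g(u)+g(v)}{r(e)}.\label{eq:score}
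\end{align}
\end{lem}

\begin{proof}
Let $\phi(e)=a(e)/r(e)$ for $e\in A$ and $\phi(e)=0$ otherwise, and put $Z=\sum_{e\in T}\phi(e)$. Then
\[
I_A=\Cov(f,Z)=\sum_e\phi(e)^2r(e).
\]
The matrix $(Y(e,e')^2)$ is positive semidefinite by Schur's product theorem. Hence
\[
\Var Z=\sum_e\phi(e)^2r(e)-\sum_{e,e'}\phi(e)\phi(e')Y(e,e')^2\le I_A.
\]
Since $Z$ is a function of $T\cap A$, the Cauchy--Schwarz inequality gives \eqref{eq:bessel}.

Now give each edge $e$ the conductance $\exp(\epsilon\phi(e))$. The derivative at $\epsilon=0$ of the mean of $f$ under the weighted spanning tree law is $\Cov(f,Z)$. We compute this derivative again with Wilson's algorithm.

The branches in $G$ are determined by their starting points, by $S$, and by the branches in $G/S$. So the mean of $f$ is the mean of a function $\Phi$, with $|\Phi|\le1$, of $k$ independent $\rho$-points and of the weighted walks on $G/S$ from these points to $\partial$. The function $\Phi$ does not depend on $\epsilon$. Consider one walk, with positions $X_0,\dots,X_\tau$ and edges $e_0,\dots,e_{\tau-1}$. The logarithmic derivative of its probability at $\epsilon=0$ is
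\[
\sigma=\sum_{j<\tau}\big(\phi(e_j)-\E[\phi(e_j)\mid X_j]\big).
\]
We may differentiate under the expectation because $\tau$ has exponential tails. This gives $I_A=\E[\Phi\,(\sigma_1+\dots+\sigma_k)]$, where the $\sigma_i$ are independent copies of $\sigma$.

The variable $\sigma$ is a sum of martingale differences, and the walk crosses the edge $\{u,v\}$ on average $g(u)+g(v)$ times. Therefore
\[
I_A^2\le k\,\E\sigma^2\le k\sum_{e=\{u,v\}}\phi(e)^2\big(g(u)+g(v)\big)\le kI_A\max_{e=\{u,v\}\in A}\frac{g(u)+g(v)}{r(e)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:influence}]
Let $\delta=(R_SD)^{1/3}$. If $\delta=0$, then $\rho$ is carried by the component of $\partial$, so $S$ determines $f$ and $I(S)=0$. Also $I(S)\le1$ by \eqref{eq:bessel}. We may thus assume that $0<\delta\le1$.

Put $M=\delta/D$ and $U=\{g>M\}$. Then $\partial\notin U$ and $R_S/M=\delta^2$. Write each edge as $e=\{u,v\}$ with $g(u)\le g(v)$, and split the edges into three sets:
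\[
A_1=\{g(u)>M\},\qquad A_2=\{g(u)\le M,\ g(v)\le M+\delta r(e)\},
\]
\[
A_3=\{g(u)\le M,\ g(v)>M+\delta r(e)\}.
\]

Conditioning on $T\cap A_1$ contracts or deletes edges with both ends in $U$. This does not affect the walks until they hit $U$. For a walk started from $\rho$, the process $g(X_j)$ is a non-negative supermartingale with initial mean $R_S$, so the walk hits $U$ with probability at most $\delta^2$. Hence $|\E[f\mid T\cap A_1]-\E f|\le2\min(1,k\delta^2)$, and \eqref{eq:bessel} gives $I_{A_1}\le4k\delta^2$.

Every edge of $G/S$ has an end of degree at most $D$, so $r(e)\ge1/D$. By \eqref{eq:score}, $I_{A_2}\le k(2MD+\delta)=3k\delta$.

Finally, every edge with exactly one end in $U$ carries a positive current out of $U$. These currents add up to $\rho(U)\le R_S/M=\delta^2$. An edge $e\in A_3$ carries more than $\delta r(e)$, so $\sum_{e\in A_3}r(e)\le\delta$. Since $|a(e)|\le2r(e)$, we get $I_{A_3}\le4\delta$. The three bounds add up to at most $11k\delta$.
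\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Proposition~\ref{prop:influence} and H\"older's inequality,
\[
\E I(S_s)\le11k\,(\E R_{S_s})^{1/3}(\E D_s)^{1/3}.
\]
The two identities of Lemma~\ref{lem:reveal} complete the proof.
\end{proof}

\section{Cutting down the three-dimensional tree}\label{sec:three}

\subsection{An overview of the proof}

A branch of diameter $r$ has about $r^\beta$ edges. So the large fragments of $S_p$ should have diameter about
\[
\xi=\xi(p):=p^{-1/\beta}.
\]
Such a fragment has about $\xi^3$ vertices, and \eqref{eq:es} suggests that a proportion $\xi^{-\alpha}$ of them is adjacent to another fragment. Its boundary should thus have about $\xi^{3-\alpha}=\xi/p$ edges. To obtain the exact threshold, we may lose a small power of $n/\xi$ in this estimate, but no factor which grows with $\xi$ alone.

\begin{prop}\label{prop:boundary}
For the wired UST of $\Lambda_n$, we have $\E|\gamma_x|\le Cn^\beta$ for every $x$. If $\xi(p)\le n$, then
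\[
\E D_p\le C\,(n/\xi)^{1/4}\,\xi/p.
\]
\end{prop}

The proof is given in Section~\ref{sec:boundary}. We first derive the theorem from it.

\subsection{Proof of Theorem~\ref{thm:three}}

\noindent\emph{Proof of a)} Since $V_p(f)\le1$, we may assume that $\xi(p)\le n$. The Green function of $\Lambda_n$ is at most $C/(1+|x-y|)$, so $R(\rho)\le C/n$. By Proposition~\ref{prop:boundary}, $sR(\rho)\E D_s\le C(\xi(s)/n)^{3/4}$ for $s\ge p$. Theorem~\ref{thm:general} gives
\[
V_p(f)\le Ck\int_p^1(sn^\beta)^{-1/(4\beta)}\,\frac{ds}s\le Ck\,(pn^\beta)^{-1/(4\beta)}.
\]

\noindent\emph{Proof of c)} If none of the $k$ branches is cut, then $\Gamma_n(T)=\Gamma_n(T^p)$. By Jensen's inequality and Proposition~\ref{prop:boundary},
\begin{equation}\label{eq:same}
\Pb\big(\Gamma_n(T)=\Gamma_n(T^p)\big)\ge(1-p)^{Ckn^\beta}.
\end{equation}
This proves c). The bound on $\E|\gamma_x|$ also shows that $\Gamma_n(T)$ is tight.

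\medskip
\noindent\emph{Proof of b)} Suppose that $p_nn^\beta$ stays bounded along a subsequence. By \eqref{eq:same}, every limit of the joint law along it charges the diagonal. Its marginals have no atoms. Indeed, for $z\ne z_1$, the walk from $x_1$ comes within distance $\epsilon n$ of $nz$ with probability $O(\epsilon)$. So the limit is not a product measure.

Suppose now that $p_nn^\beta\to\infty$. It suffices to show that $V_{p_n}(\Psi\circ\Gamma_n)\to0$ for every bounded Lipschitz function $\Psi$. Let $f_\epsilon(T)$ be the average of $\Psi(\Gamma_n(T))$ when each $x_i$, $i\ge1$, is replaced by an independent uniform point of $B(x_i,\epsilon n)$. Up to a factor $C\epsilon^{-3k}$, this is a $k$-branch observable. So $V_{p_n}(f_\epsilon)\to0$ by a), and it remains to prove that
\begin{equation}\label{eq:approx}
\lim_{\epsilon\to0}\limsup_{n\to\infty}\E\big[(f_\epsilon(T)-\Psi(\Gamma_n(T)))^2\big]=0.
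\end{equation}

Couple $T$ and $\cU$ so that $T\subset\cU$ on the edges inside $\Lambda_n$. The difference of the Green functions of $\Z^3$ and $\Lambda_n$ is harmonic in each variable, and it is $O(1/n)$ within distance $cn$ of $x_i$. Its mixed second differences are therefore $O(n^{-3})$ near $x_i$. By the resistance formula, $\Pb(e\in\cU)-\Pb(e\in T)\le Cn^{-3}$ for the edges there. For small fixed $\delta$, the two trees thus agree on $B(x_i,\delta n)$ with probability at least $1-C\delta^3$.

Take $\delta=\lambda\epsilon$ and apply (U1), with $\lambda$ large and then $\epsilon$ small. With probability arbitrarily close to one, every point of $B(x_i,\epsilon n)$ is joined to $x_i$ in $T$ by a path of length at most $\lambda(\epsilon n)^\beta$ inside $B(x_i,\lambda\epsilon n)$. On this event, moving the points changes $\Gamma_n$ by at most $C\lambda\epsilon$. This proves \eqref{eq:approx}.\qed

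\section{Cutting down a high-dimensional tree}\label{sec:high}

Here the graph has no natural root, and a walk run until it hits a single vertex visits too much of the graph. We first treat graphs rooted at a large set, and then take this set to be a short path of the tree itself.

\subsection{Graphs rooted at a large set}

\begin{prop}\label{prop:rooted}
Let $G$ be a connected regular graph with $N$ vertices, and identify a non-empty proper subset $W$ of the vertices to form the root. If $\rho$ is the image of the uniform measure, then every $k$-branch observable satisfies
\[
V_p(f)\le Ck\,\theta_W^{7/18}\,(p\sqrt N)^{-1/9},
\]
where $C$ is universal.
\end{prop}

\begin{proof}
Write $\Delta$ for the degree and $\theta=\theta_W\ge1$. Let $m(x,y)$ be the mean number of visits to $y$ before $\tau_W$ by the lazy walk from $x$. By symmetry and \eqref{eq:theta}, $\sum_ym(x,y)^2\le\theta$. Hence
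\begin{equation}\label{eq:Rhigh}
R(\rho)=\frac1{2\Delta N^2}\sum_{x,y}m(x,y)\le\frac1\Delta\sqrt{\frac\theta N}.
\end{equation}

We next compare the length of a loop-erased walk with the duration of the walk, as in \cite{Hu}. Let $U\supset W$ and $A\subset U\setminus W$. Let $\eta$ be the loop-erasure of the walk from a uniform vertex to $U$. Given $\eta$, the walk is recovered by inserting a loop at each vertex of $\eta$ but the last. This loop avoids $U$ and the earlier vertices of $\eta$, and it is chosen with probability proportional to its weight \cite[Chapter 9]{LL}. By \eqref{eq:theta}, $\E[\tau_U\mid\eta]\le\theta|\eta|$. Markov's inequality and stationarity give
\[
\Pb(|\eta|\le j,\ \eta\text{ ends in }A)\le2\,\Pb(\tau_A\le2\theta j)\le2(2\theta j+1)|A|/N.
\]
Summing by parts, we obtain for $0<s<1$ and $i\in\{0,1\}$
\begin{equation}\label{eq:attach}
\E\big[|\eta|^i(1-s)^{|\eta|};\ \eta\text{ ends in }A\big]\le\frac{C\theta|A|}{s^{1+i}N}.
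\end{equation}

Run Wilson's algorithm from three independent uniform vertices. Suppose that they lie in the same fragment of $S_s$, other than that of the root. Then the first branch is cut. Let $A_1$ be the set of its vertices before the first cut; its size is dominated by a geometric variable of mean $1/s$. The second path $\eta$ of the algorithm must be uncut and end in $A_1$. The third must be uncut and end in $A_1\cup\eta$. By \eqref{eq:attach}, all this has probability at most
\[
\frac{C\theta^2}{s^2N^2}\,\E\big[|A_1|^2+|A_1|/s\big]\le\frac{C\theta^2}{s^4N^2}.
\]
So the sum of the cubes of the sizes of these fragments has mean at most $C\theta^2N/s^4$, and $\E D_s\le C\Delta(\theta^2N/s^4)^{1/3}$. Together with \eqref{eq:Rhigh}, this gives
\[
sR(\rho)\E D_s\le C\theta^{7/6}(s\sqrt N)^{-1/3}.
\]
We conclude by Theorem~\ref{thm:general}.
\end{proof}

\subsection{Rooting at a short path: Proof of Theorem~\ref{thm:high}}

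Let $k\ge2$, let $x_1,\dots,x_k$ be independent uniform vertices, and let $\Sigma$ be the subtree of $T$ which they span. Let $\Psi$ be a continuous function of the distances $d_T(x_i,x_j)/\ell_N$, with $|\Psi|\le1$, and put $f(T)=\E[\Psi\mid T]$. Such functions are continuous for the GHP topology. They separate compact measured metric spaces of full support, and their means determine the law of such a space. The pair of trees is tight by \eqref{eq:crt}, so it suffices to study these functions.

If $p_N\sqrt N\to0$, then $\Sigma$ is uncut with probability tending to one. So $f(T)-f(T^p)\to0$ in $L^1$, which proves the last assertion.

Suppose that $p_N\sqrt N$ stays bounded along a subsequence. Then $p_N\le q:=1-e^{-b/\ell_N}$ along it, for some $b>0$. Take $k=2$ and $\Psi=\exp(-b\,d_T(x_1,x_2)/\ell_N)$. Let $H\in[0,1]$ be the sum of the squared masses of the fragments of $S_q$. Then $\E[H\mid T]=f(T)$, and so
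\[
\Var f=\Cov(H,f)\le V_q(f)^{1/2}\le V_{p_N}(f)^{1/2}.
\]
The limit in law of $f$ is not constant. Indeed, its mean is less than one, while the CRT has arbitrarily small diameter with positive probability. Thus $V_{p_N}(f)$ stays away from zero, and the two trees are not independent in the limit.

From now on, $p_N\sqrt N\to\infty$. We must show that $V_{p_N}(f)\to0$. Let $y,y'$ be two more independent uniform vertices, let $W$ be the path between them in $T$, and let
\[
\cA=\{d_T(y,y')\le\epsilon\ell_N\}.
\]
Write $\bar\Psi=\Psi-\E\Psi$. The next lemma says that conditioning on $\cA$ and revealing $W$ has little effect.

\begin{lem}\label{lem:seed}
For $0<\epsilon\le1$, with $C$ depending only on $k$,
\[
\limsup_{N\to\infty}\E\Big|\frac{\Pb(\cA\mid T)}{\Pb(\cA)}-1\Big|\le C\epsilon
\qquad\text{and}\qquad
\limsup_{N\to\infty}\E\Big[\big|\E[\bar\Psi\mid W]\big|\ \Big|\ \cA\Big]\le C\epsilon.
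\]
\end{lem}

\begin{proof}
Given some sample points, the subtree they span equals a prescribed candidate exactly when that candidate is contained in $T$. By negative association,
\begin{equation}\label{eq:na}
\Pb(w\cup w'\subset T)\le\Pb(w\subset T)\,\Pb(w'\subset T)
\end{equation}
for disjoint sets of edges $w,w'$. By line-breaking, $\Pb(\cA)\to1-e^{-\epsilon^2/2}\ge c\epsilon^2$.

Define $W'$ and $\cA'$ from a second pair of uniform points in the same tree. By \eqref{eq:na},
\[
\E\big[\Pb(\cA\mid T)^2\big]\le\Pb(\cA)^2+\Pb(\cA\cap\cA',\ W\text{ and }W'\text{ share an edge}).
\]
On the last event, the four points span a subtree of length at most $2\epsilon\ell_N$. In the limit, this requires three line-breaking points in $[0,2\epsilon]$, which has probability $O(\epsilon^6)$. So the variance of $\Pb(\cA\mid T)/\Pb(\cA)$ is asymptotically $O(\epsilon^2)$. This proves the first bound.

By \eqref{eq:na} again, the law of $(W,\Sigma)$ given $\cA$ is dominated, on edge-disjoint pairs, by the product of the law of $W$ given $\cA$ and the law of $\Sigma$. Here both subtrees carry their sample points. The total variation distance between these two probability measures is therefore at most
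\[
\kappa:=\Pb(W\text{ and }\Sigma\text{ share an edge}\mid\cA),
\]
and the second quantity in the lemma is at most $4\kappa$.

To bound $\kappa$, add $y$ and then $y'$ to $\Sigma$ by line-breaking. The segment of $y$ must have length at most $\epsilon$, which has probability $O(\epsilon)$. The segment of $y'$ must have length at most $\epsilon$ and be attached within distance $\epsilon$ of $y$. If the current tree has length $L$, this has conditional probability at most $\epsilon(L+\epsilon)\min(1,Ck\epsilon/L)\le Ck\epsilon^2$. Dividing by $\Pb(\cA)$ gives $\limsup\kappa\le C\epsilon$.
\end{proof}

Let $H$ now be the sign of $\E[\bar\Psi\mid S_p]$. Given $T$, the event $\cA$ is independent of $S_p$ and of the $x_i$. So, by the first bound of Lemma~\ref{lem:seed},
\[
\E\big|\E[f\mid S_p]-\E f\big|=\E[H\bar\Psi]\le\E[H\bar\Psi\mid\cA]+C\epsilon+o(1).
\]
Given $W$, the rest of $T$ is the UST of the graph rooted at $W$, and $f$ is a $k$-branch observable of this tree. The cuts on $W$ are independent of everything else. Proposition~\ref{prop:rooted} therefore gives
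\[
\E[H\bar\Psi\mid W]\le\big|\E[\bar\Psi\mid W]\big|+\min\Big(1,\ Ck\,\theta_W^{7/18}(p_N\sqrt N)^{-1/9}\Big)^{1/2}.
\]
For fixed $\epsilon$, the probability of $\cA$ is bounded below. By \eqref{eq:mns}, the mean of the last term given $\cA$ tends to zero. With the second bound of Lemma~\ref{lem:seed}, we get
\[
\limsup_{N\to\infty}\E\big|\E[f\mid S_p]-\E f\big|\le C\epsilon.
\]
Since $\epsilon$ is arbitrary and $f$ is bounded, $V_{p_N}(f)\to0$.\qed

\section{The edge-swap chain: Proof of Corollary~\ref{cor:swap}}\label{sec:swap}

Let $P_t$ be the semigroup of the chain.

\begin{lem}\label{lem:swap}
On every finite connected multigraph, if $\Var f\le1$, then
\[
\Var(P_tf)\le V_p(f)^{1/2}+(p/t)^{1/2},\qquad t>0,\quad 0<p\le1.
\]
\end{lem}

\begin{proof}
The Dirichlet form of the chain is $\mathcal E(h)=\E\sum_{e\in T}\Var_{T-e}(h)$, where $\Var_S$ is the variance over the spanning trees containing $S$. By \cite[Theorem 1.1]{ALOV}, applied to the bases of a graphic matroid, the chain has spectral gap at least one on every multigraph. On $G/S$, this reads
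\[
\Var_S(h)\le\E_S\sum_{e\in T\setminus S}\Var_{T-e}(h).
\]
Taking $S=S_p$ and averaging, we obtain $\E\Var(h\mid S_p)\le p\,\mathcal E(h)$.

We may assume that $\E f=0$. Put $h=P_{2t}f$. Then $\E h^2\le1$ and $\mathcal E(h)\le\sup_{\lambda\ge0}\lambda e^{-4t\lambda}\le1/t$. Hence
\[
\Var(P_tf)=\E[fh]=\E\big[\E[f\mid S_p]\,h\big]+\E\big[f\,(h-\E[h\mid S_p])\big]\le V_p(f)^{1/2}+(p/t)^{1/2}.\qedhere
\]
\end{proof}

If $t_nn^\beta\to\infty$, choose $p_n\le1$ with $p_nn^\beta\to\infty$ and $p_n/t_n\to0$. For the test functions $f=\Psi\circ\Gamma_n$ of Section~\ref{sec:three}, Lemma~\ref{lem:swap} gives $\Var(P_{t_n}f)\to0$. This proves asymptotic independence. If $t_nn^\beta\to0$, then with probability tending to one no edge of the $k$ branches is removed before time $t_n$. The high-dimensional case is identical, with $\sqrt N$ in place of $n^\beta$ and the test functions of Section~\ref{sec:high}.\qed

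\section{The boundary of the fragments: Proof of Proposition~\ref{prop:boundary}}\label{sec:boundary}

\subsection{Separating two neighbours}

Let $\mathsf G$ be the Green function of simple random walk on $\Z^3$. For a self-avoiding path $\eta$, let $\mu(\eta)$ be the sum of $6^{-|\omega|}$ over the finite walks $\omega$ whose loop-erasure is $\eta$. Then \cite[Chapter 9]{LL}
\[
\mu(\eta)=6^{-|\eta|}\det\big(\mathsf G(y,y')\big)_{y,y'\in\eta}.
\]
The infinite loop-erased walk begins with $\eta$ with probability $\mu(\eta)$ times the probability that a walk from the end of $\eta$ never returns to $\eta$. The same holds in a wired domain, where the walks are killed at the boundary and $\mu(\eta)$ is replaced by a smaller weight.

For $x\in\eta$ and $a\ge1$, let $\Esc_\eta(x,a)$ be the probability that a walk from $x$, stopped on leaving $B(x,a)$, does not visit $\eta$ after time $0$. Put $\Esc_\eta(x,a)=1$ for $a<1$. The next lemma decouples the two ends of a path, in the manner of \cite{BMa,Sh}.

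\begin{lem}\label{lem:ends}
If $0\le a,b\le|x-z|/10$, then
\[
\sum_{\eta:\,x\to z}\mu(\eta)\Esc_\eta(x,a)\Esc_\eta(z,b)\le\frac{C(1+a)^{-\alpha}(1+b)^{-\alpha}}{1+|x-z|}.
\]
\end{lem}

\begin{proof}
Assume that $a,b\ge1$. If a radius is smaller, the corresponding end segment below is a single point and its escape factors are omitted.

Let $\eta_1$ be a self-avoiding path from $x$, stopped on leaving $B(x,a)$. Let $E(\eta_1)$ be the probability that a walk from its end leaves $B(x,3a)$ before returning to $\eta_1$. A walk started outside $B(x,3a)$ avoids $B(x,a+1)$ with probability at least $c$. So $\mu(\eta_1)E(\eta_1)$ is at most $C$ times the probability that the infinite loop-erased walk begins with $\eta_1$. By \eqref{eq:es},
\begin{equation}\label{eq:oneend}
\sum_{\eta_1}\mu(\eta_1)E(\eta_1)\Esc_{\eta_1}(x,a)\le Ca^{-\alpha}.
\end{equation}

For a path $\eta$ from $x$ to $z$, let $\eta_1$ be its initial segment as above. Let $\eta_2$ be the initial segment of the reversed path, stopped on leaving $B(z,b)$. The sum of $\mu(\eta)$ over the paths with given $\eta_1,\eta_2$ equals
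\[
6^{-|\eta_1|-|\eta_2|}\det\big(\mathsf G(y,y')\big)_{y,y'\in\eta_1\cup\eta_2}\cdot H,
\]
where $H$ is the total weight of the walks between the ends of $\eta_1$ and $\eta_2$ which otherwise avoid both. By Fischer's inequality, the factor before $H$ is at most $\mu(\eta_1)\mu(\eta_2)$. Split each walk counted by $H$ at its first exit from $B(x,3a)$ and at its last entrance into $B(z,3b)$. This gives $H\le CE(\eta_1)E(\eta_2)/|x-z|$. Finally, replacing $\eta$ by $\eta_1$ or $\eta_2$ increases the escape probabilities. We conclude by applying \eqref{eq:oneend} at both ends.
\end{proof}

The first claim of Proposition~\ref{prop:boundary} follows. Write $d(z)$ for the distance from $z$ to the complement of the domain. Lemma~\ref{lem:ends}, with $a=0$ and $b=\min(|x-z|,d(z))/10$, gives
\[
\E|\gamma_x|=\sum_{z\in\Lambda_n}\Pb(z\in\gamma_x)\le C\sum_{z\in\Lambda_n}\frac{(1+|x-z|)^{-\alpha}+d(z)^{-\alpha}}{1+|x-z|}\le Cn^{2-\alpha}=Cn^\beta.
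\]

\begin{lem}\label{lem:neigh}
Suppose that $0\le r\le\xi(p)$ and $B(u,r)\subset\Lambda_n$. Let $A(u,r)$ be the event that some neighbour of $u$ is not joined to $u$ by edges of $S_p$ inside $B(u,r)$. Then $\Pb(A(u,r))\le C(1+r)^{-\alpha}$.
\end{lem}

\begin{proof}
We may assume that $r\ge100$. The event is decreasing, so we may replace $T$ by the wired UST of $B(u,r)$. Fix a neighbour $v$ of $u$, and run Wilson's algorithm from $u$ and then from $v$. If the two branches do not meet inside the ball, the walk from $v$ avoids the part of $\gamma_u$ before its exit from $B(u,r/4)$. By \eqref{eq:oneend}, this has probability at most $Cr^{-\alpha}$.

If they meet, the length of the path from $u$ to $v$ is the number of vertices on exactly one of the two branches. We claim that, for $L=|z-u|\ge20$,
\begin{equation}\label{eq:diff}
\Pb(z\in\gamma_u\setminus\gamma_v)\le CL^{-1-\alpha}\min(L,d(z))^{-\alpha}.
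\end{equation}
Given that $\gamma_u$ begins with a path $\eta$ from $u$ to $z$, the rest of it is the loop-erasure of a walk from $z$ conditioned to reach $\partial$ before returning to $\eta$. So the left side of \eqref{eq:diff} is at most $\sum_\eta\mu(\eta)Q(\eta)$, where $Q(\eta)$ is the probability of the following event: a walk $X$ from $z$ reaches $\partial$ before returning to $\eta$, and an independent walk from $v$ hits $X$ or $\partial$ before $\eta$.

Let $b=\min(L,d(z))/10$. Let $a$ be the largest power of two in $[1,L/10]$ such that $X$ avoids $B(u,a+1)$, with $a=0$ if there is none. Unless $a$ takes its largest possible value, $X$ hits $B(u,2a+2)$ after leaving $B(z,b)$. This has conditional probability at most $C(1+a)/L$. Moreover, the walk from $v$ must leave $B(u,a)$ without hitting $\eta$. Hence
\[
Q(\eta)\le C\sum_a\frac{1+a}L\,\Esc_\eta(u,a)\Esc_\eta(z,b).
\]
Since $\alpha<1$, Lemma~\ref{lem:ends} now gives \eqref{eq:diff}.

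The same argument applies with $u$ and $v$ exchanged. Summing over $z$, the mean number of vertices on exactly one branch is at most $Cr^{2-2\alpha}=Cr^{\beta-\alpha}$. So the probability that the branches meet and that the path from $u$ to $v$ is cut is at most $Cpr^{\beta-\alpha}\le Cr^{-\alpha}$.
\end{proof}

\subsection{Counting the exposed vertices}

Call a vertex of $\Lambda_n$ \emph{exposed} if one of its edges leads to another fragment.

\begin{lem}\label{lem:moments}
Let $Q$ be the intersection of $\Lambda_n$ with a cube of side $\lceil\xi\rceil$, and let $J(Q)$ be its number of exposed vertices. For each integer $m\ge1$,
\[
\E J(Q)^m\le C_m(\xi/p)^m.
\]
\end{lem}

\begin{proof}
For $u_1,\dots,u_m\in Q$, let
\[
r_i=\min\Big(\xi,\ d(u_i)-1,\ \tfrac13\min_{j\ne i}|u_i-u_j|\Big).
\]
If $u_i$ is exposed, then $A(u_i,r_i)$ occurs. These events are decreasing and depend on disjoint sets of edges. Put $h(u)=\min(\xi,d(u))^{-\alpha}$ and $K(u,v)=(1+|u-v|)^{-\alpha}$. By negative association and Lemma~\ref{lem:neigh},
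\[
\E J(Q)^m\le C_m\sum_{u_1,\dots,u_m\in Q}\ \prod_{i=1}^m\Big(h(u_i)+\sum_{j\ne i}K(u_i,u_j)\Big).
\]
Since $\alpha<1$, each of the quantities
\[
\sum_{u\in Q}h(u),\qquad\max_{v\in Q}\sum_{u\in Q}K(u,v),\qquad\Big(\sum_{u,v\in Q}K(u,v)^2\Big)^{1/2}
\]
is at most $C\xi^{3-\alpha}=C\xi/p$.

Expand the product. In each term, an index $i$ either carries a factor $h$ or points to another index $j$. Sum successively over the variables to which no remaining index points. Each such sum costs at most $C\xi/p$. What is left is a union of cycles. A cycle of length $l\ge2$ contributes the trace of $K^l$ on $Q$, which is at most the $l$-th power of the third quantity above.
\end{proof}

\subsection{The diameter of the fragments}

\begin{lem}\label{lem:diam}
Suppose that $\xi\le n$, and let $\Xi$ be the largest Euclidean diameter of a fragment not containing $\partial$. Then, for $t\ge1$,
\[
\Pb(\Xi\ge t\xi)\le C(n/\xi)^3e^{-ct}.
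\]
\end{lem}

\begin{proof}
Let $r=4\lceil K\xi\rceil$, where $K$ is a large constant. Tile $\Z^3$ by cubic cells of side $r/4$, and choose a central vertex $y$ in each. Call a cell \emph{bad} if the edges of $S_p$ with both ends in $B(y,r)\cap\Lambda_n$ join two points at distance at least $r/10$. This event is increasing, so its probability only grows if we replace $T$ by $\cU$. We show that it is small when $K$ is large, uniformly in $p$.

Fix $\epsilon>0$. By (U2) and (U3), there are constants $\lambda$ and $j$ such that the following holds with probability at least $1-\epsilon$, with $L=r^\beta/\lambda$. Points of $B(y,r)$ at Euclidean distance at least $r/10$ are at $d_{\cU}$-distance at least $L$, and $B(y,r)$ is covered by $j$ intrinsic balls of radius $L/10$. The path between two such points then contains the middle part of the path between two of the centres, obtained by removing $\lfloor L/10\rfloor$ edges at each end. This part has at least $L/2$ edges. So a cell is bad with probability at most
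\[
\epsilon+j^2(1-p)^{L/2}\le\epsilon+j^2\exp\big(-K^\beta/(2\lambda)\big),
\]
which is at most $2\epsilon$ for $K$ large.

Among any $l$ cells, there are at least $cl$ whose balls $B(y,r)$ are disjoint. By negative association, the $l$ cells are all bad with probability at most $(2\epsilon)^{cl}$. Choose $\epsilon$ so that $6(2\epsilon)^c\le e^{-1}$. A self-avoiding nearest-neighbour path of $l$ bad cells starting in $\Lambda_n$ then exists with probability at most $C(n/\xi)^3e^{-l}$. Finally, if a fragment has diameter at least $t\xi>2r$, all the cells it meets are bad, and they contain such a path with $l\ge ct/K$. Bounded values of $t$ are covered by enlarging $C$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:boundary}]
Partition $\Lambda_n$ into at most $C(n/\xi)^3$ sets $Q$ as in Lemma~\ref{lem:moments}. A fragment not containing $\partial$ meets at most $C(1+\Xi/\xi)^3$ of them, and each edge leaving it starts from an exposed vertex. Hence
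\[
D_p\le C(1+\Xi/\xi)^3\max_QJ(Q).
\]
By Lemma~\ref{lem:diam}, the variable $(1+\Xi/\xi)^3$ has $L^2$ norm at most $C\log^3(2n/\xi)$. By Lemma~\ref{lem:moments} with $m=24$, the maximum has $L^2$ norm at most $C(n/\xi)^{1/8}\xi/p$. The Cauchy--Schwarz inequality gives $\E D_p\le C(n/\xi)^{1/4}\xi/p$.
\end{proof}

{\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{ABH} L.~Addario-Berry, N.~Broutin and C.~Holmgren. Cutting down trees with a Markov chainsaw. \emph{Ann. Appl. Probab.} 24, 2014.

\bibitem{Al} D.~Aldous. The continuum random tree III. \emph{Ann. Probab.} 21, 1993.

\bibitem{AP} D.~Aldous and J.~Pitman. The standard additive coalescent. \emph{Ann. Probab.} 26, 1998.

\bibitem{ALOV} N.~Anari, K.~Liu, S.~Oveis Gharan and C.~Vinzant. Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid. \emph{Ann. of Math.} 199, 2024. arXiv:1811.01816.

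\bibitem{ACHS} O.~Angel, D.~A. Croydon, S.~Hernandez-Torres and D.~Shiraishi. Scaling limits of the three-dimensional uniform spanning tree and associated random walk. \emph{Ann. Probab.} 49, 2021.

\bibitem{ANS} E.~Archer, A.~Nachmias and M.~Shalev. The GHP scaling limit of uniform spanning trees in high dimensions. \emph{Comm. Math. Phys.} 405, 2024. arXiv:2112.01203.

\bibitem{BMa} M.~T. Barlow and R.~Masson. Exponential tail bounds for loop-erased random walk in two dimensions. \emph{Ann. Probab.} 38, 2010.

\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm. Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES} 90, 1999.

\bibitem{BDW} S.~Benoist, L.~Dumaz and W.~Werner. Near-critical spanning forests and renormalization. \emph{Ann. Probab.} 48, 2020.

\bibitem{BMi} J.~Bertoin and G.~Miermont. The cut-tree of large Galton--Watson trees and the Brownian CRT. \emph{Ann. Appl. Probab.} 23, 2013.

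\bibitem{BW} N.~Broutin and M.~Wang. Cutting down $\boldsymbol p$-trees and inhomogeneous continuum random trees. \emph{Bernoulli} 23, 2017. arXiv:1408.0144.

\bibitem{CP} M.~Camarri and J.~Pitman. Limit distributions and random trees derived from the birthday problem with unequal probabilities. \emph{Electron. J. Probab.} 5, 2000.

\bibitem{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{Proc. FOCS}, 2022.

\bibitem{GPS} C.~Garban, G.~Pete and O.~Schramm. The Fourier spectrum of critical percolation. \emph{Acta Math.} 205, 2010.

\bibitem{Hu} T.~Hutchcroft. Universality of high-dimensional spanning forests and sandpiles. \emph{Probab. Theory Related Fields} 176, 2020.

\bibitem{IP} O.~Israeli and Y.~Peled. Noise sensitivity of the minimum spanning tree of the complete graph. arXiv:2306.07357.

\bibitem{Ko} G.~Kozma. The scaling limit of loop-erased random walk in three dimensions. \emph{Acta Math.} 199, 2007.

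\bibitem{La} G.~F. Lawler. Loop-erased random walk. In \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.

\bibitem{LL} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{LS} X.~Li and D.~Shiraishi. One-point function estimates for loop-erased random walk in three dimensions. \emph{Electron. J. Probab.} 24, 2019.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{MM} A.~Meir and J.~W. Moon. Cutting down random trees. \emph{J. Austral. Math. Soc.} 11, 1970.

\bibitem{MNS} P.~Michaeli, A.~Nachmias and M.~Shalev. The diameter of uniform spanning trees in high dimensions. \emph{Probab. Theory Related Fields} 179, 2021.

\bibitem{Mo} B.~Morris. The components of the wired spanning forest are recurrent. \emph{Probab. Theory Related Fields} 125, 2003.

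\bibitem{PR} Y.~Peres and D.~Revelle. Scaling limits of the uniform spanning tree and loop-erased random walk on finite graphs. arXiv:math/0410430.

\bibitem{Pi} J.~Pitman. Coalescent random forests. \emph{J. Combin. Theory Ser. A} 85, 1999.

\bibitem{Sc} A.~Schild. An almost-linear time algorithm for uniform random spanning tree generation. \emph{Proc. STOC}, 2018.

\bibitem{SS} O.~Schramm and J.~E. Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.} 171, 2010.

\bibitem{Sh} D.~Shiraishi. Growth exponent for loop-erased random walk in three dimensions. \emph{Ann. Probab.} 46, 2018.

\end{thebibliography}
}

\end{document}
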